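# Algebraic curves minimize genus among quasiconformally flat surfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** A smooth algebraic curve has the least genus among smoothly embedded surfaces in its homology class, but in general not among topologically flat ones. We prove that a curve of non-negative self-intersection is still genus-minimizing when its competitors are only quasiconformally flat. This holds in every algebraic surface, including $\mathbb{CP}^2$, and for symplectic surfaces in every closed symplectic 4-manifold.

## 1. Introduction

The least genus of a surface in a given homology class of a 4-manifold depends on which surfaces are allowed to compete. Kronheimer [8] proved that a smooth curve $C$ in an algebraic surface $X$ has least genus among smoothly embedded surfaces. He assumed that $X$ is simply connected, that $C\cdot C>0$, and that certain Donaldson invariants are positive. Seiberg–Witten theory removed these hypotheses. Kronheimer and Mrowka [9] treated $\mathbb{CP}^2$, Morgan, Szabó and Taubes [14] treated symplectic surfaces with $C\cdot C\ge0$, and Ozsváth and Szabó [16] treated all symplectic surfaces. For topologically flat competitors the statement is false, already in $\mathbb{CP}^2$ (Rudolph [19]).

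Between these two categories lies the quasiconformal one, to which Donaldson and Sullivan [5] extended Yang–Mills theory. No such extension of Seiberg–Witten theory is known. Nor do we know how to replace a quasiconformal surface by a smooth one of the same genus. The theorems above therefore do not decide the question in this category.

An orientation-preserving open embedding $\phi$ of one smooth 4-manifold in another is *quasiconformal* if it is of class $W^{1,4}_{\rm loc}$ and $|d\phi|^4/\det d\phi$ is locally essentially bounded. A surface in $X$ is *quasiconformally flat* if it is the image of a smooth, closed, connected, oriented surface $\Sigma\subset U$ under a quasiconformal embedding $U\to X$. In other words, it has a quasiconformal tubular neighbourhood. A bi-Lipschitz tubular neighbourhood is a special case.

**Conjecture 1.** *Let $C$ be a connected embedded symplectic surface in a closed symplectic 4-manifold $X$. Then every quasiconformally flat surface homologous to $C$ has genus at least $g(C)$.*

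**Theorem 2.** *Conjecture 1 is true whenever $C\cdot C\ge0$.*

There is no condition on $\pi_1(X)$, on $b^+(X)$ or on the invariants of $X$. Thus the theorem contains the genus theorems of [8], [9] and [14], and extends them to the larger class of competitors. We do not prove the conjecture for $C\cdot C<0$, where only the smooth case [16] is known. Nor do we treat surfaces that are merely locally quasiconformally flat.

For example, a quasiconformally flat surface of degree $d>0$ in $\mathbb{CP}^2$ has genus at least $(d-1)(d-2)/2$. So Rudolph's surfaces have topological tubular neighbourhoods but no quasiconformal ones. The Milnor conjecture extends as well. Suppose that a surface in $B^4$ bounds the $(a,b)$ torus knot and has a quasiconformal tubular neighbourhood which is smooth near the boundary. Substituting it for the Milnor fibre inside a smooth plane curve shows that its genus is at least $(a-1)(b-1)/2$.

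The proof uses instantons, as [8] does. In §2 we show that a relative Donaldson invariant factors through the Floer homology of a quasiconformally embedded 3-manifold. The local analysis follows the ideas of [5]. The additional device is a smooth window in the 3-manifold, through which unique continuation can pass. In §3 we deduce that the genus of a quasiconformally flat surface bounds the growth rate of a sequence of invariants. In §4 we compute this rate for a Lefschetz fibration, using results of Muñoz [15], Kronheimer–Mrowka [10] and Sivek [20], and reduce Theorem 2 to that case. Passing to large multiples of a class is an idea used in [8]. Lefschetz pencils were applied to the smooth problem in [17].

## 2. Instantons across a quasiconformal wall

All 4-manifolds are connected and oriented. A closed connected oriented 3-manifold $Y$ with a Hermitian line bundle $w$ is *admissible* if $w$ has odd degree on some surface. Let $I(Y)$ be its instanton Floer homology with complex coefficients, as in [10, §7]; for the foundations see [3] and [11, §3]. It is finite-dimensional and carries commuting operators $\mu(\sigma)$ for $\sigma\in H_2(Y)$.

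A smooth cobordism $V$ between admissible manifolds, with $w$ extended over it, induces a map $\Psi_V$. One end may be empty. These maps compose, and $\Psi_V\mu(\sigma)=\mu(\sigma')\Psi_V$ if $\sigma$ and $\sigma'$ are homologous in $V$. We ignore overall signs.

A quasiconformal map has a quasiconformal inverse, preserves null sets, and has an invertible derivative almost everywhere. Pull-back commutes with $d$ on $W^{1,4}$ functions and on 1-forms with $a\in L^4$, $da\in L^2$ [5]. Locally, the Jacobian lies in $L^{1+\eta}$ for some $\eta>0$ [6], and its logarithm lies in BMO [18].

**Lemma 3.** *Given a quasiconformal embedding $\phi:U\to X$ and a point $x\in U$, there is a homotopic quasiconformal embedding with the same image which is a diffeomorphism near $x$.*

*Proof.* We use Sullivan's deformation theorem, which is valid in all dimensions [22], [23, §3]. It says that a quasiconformal embedding of the ball $B(3)$ in $\mathbb R^4$, sufficiently $C^0$-close to the inclusion, can be altered inside $B(2)$ to a quasiconformal embedding equal to the identity on $B(1)$. At a point where $\phi$ has an invertible derivative, affine changes of coordinates put us in this situation. Finally, move $x$ to that point by an isotopy of $U$. ∎

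**Proposition 4.** *Let $W$ and $P$ be compact smooth 4-manifolds with boundaries $Y'$ and $Y$, and let $w$ be a line bundle on $W$. Let $\phi$ embed an open collared enlargement of $P$ quasiconformally in the interior of $W$. Suppose that $(Y',w)$ and $(Y,\phi^*w)$ are admissible, and that $\phi$ is a diffeomorphism near some point of $Y$. Put $M=W\setminus\operatorname{int}\phi(P)$. Then there is a linear map $\Theta:I(Y)\to I(Y')$ such that*

(a) $\Theta\Psi_P=\Psi_W$;

(b) *$\Theta\mu(\sigma)=\mu(\sigma')\Theta$ whenever $\phi_*\sigma=\sigma'$ in $H_2(M)$.*

The cobordism $M$ is not known to be smoothable, so we must construct its moduli spaces.

### The metric

Identify $P$ with its image. Choose a ball $B$, centred on $Y$, on which $\phi$ is a diffeomorphism, and put $Z=Y\setminus B$. Give $W$ a cylindrical end. Choose smooth metrics $g_W$ and $g_P$ which agree on $B$. Take $g_P$ to be a product on a neck $[-1,1]\times Y$ lying parallel to $Y$, inside $P$ and away from $B$.

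Let $c$ be the conformal structure of $g_P$ on $P$ and of $g_W$ elsewhere. The set $Z$ is null and $W\setminus Z$ is connected. If we use the smooth structure of $P$ on its interior, then $W\setminus Z$ is a smooth manifold on which $c$ is smooth.

Let $J=\mathrm{vol}_W/\mathrm{vol}_P$ on $P$. Choose a smooth $\theta:P\to[0,1]$, equal to 1 near $Y$ and supported between $Y$ and the neck. Put $\nu=J^\theta\mathrm{vol}_P$ on $P$ and $\nu=\mathrm{vol}_W$ elsewhere. All norms will refer to the measurable metric with conformal class $c$ and volume form $\nu$. In a small chart of $W$ or of $\operatorname{int}P$, the structure $c$ has bounded distortion, and
$$\nu=e^\psi dx,\qquad \psi\in \mathrm{BMO},\qquad e^\psi\in L^{1+\eta}.\tag{1}$$
Indeed, on $P$ the function $\psi$ is $(\theta-1)\log J$ or $\theta\log J$, up to a smooth term.

Lengthening the neck by $T$ gives $W_T$. In the limit we obtain a manifold $M^*$ with two cylindrical ends and a smooth manifold $P^*$ with one. Write $N$ for any of $W$, $W_T$ and $M^*$. We write $d^+$ for the $c$-self-dual part of $d$.

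**Lemma 5.** *Let $p>2$ be sufficiently close to 2, and put $q=2p$. In a chart as above, the inclusion $W^{1,q}\subset C^0$ is compact. There are operators $R_i$ and $Q_i$ satisfying, on compactly supported data,*
$$R_id=1,\qquad d^+Q_i=1,\qquad dR_i+Q_id^+=1.\tag{2}$$
*The maps $R_i:L^q\to W^{1,q}$ and $dQ_i:L^p\to L^p$ are bounded, and $Q_i:L^p\to L^q$ is compact. The bounds depend on $c$ only through its distortion.*

*Proof.* Extend $c$ and $\psi$ to $\mathbb R^4$, Euclidean outside a compact set. The $L^q$ norm on 1-forms and the $L^p$ norm on 2-forms are equivalent to Euclidean norms with the same weight $v=e^{(1-p/2)\psi}$. For $p$ near 2 the John–Nirenberg inequality makes $v$ an $A_2$ weight. Hence singular integrals and the maximal operator are bounded on $L^p(v)$ and $L^q(v)$ [21, Ch. V].

By Jensen's inequality and (1), small balls satisfy
$$\int_{B_r}v\ge \mathrm{const}\cdot r^{n},\qquad n=4+\frac{2(p-2)}{1+\eta}<q.$$
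So for $s=p,q$ the mean of $|f|$ on $B_r$ is at most $Cr^{-n/s}\|f\|_{L^s(v)}$. For $s=q$, Morrey's lemma gives a Hölder bound on functions with gradient in $L^q(v)$. For $s=p$, Hedberg's argument [7] bounds the first-order Riesz potential of $f$ by $C(\mathrm{Max} f)^{1-p/n}\|f\|^{p/n}$. Thus $W^{1,p}(v)$ embeds locally in $L^{pn/(n-p)}(v)$. This exponent exceeds $q$, and bounded sequences subconverge in measure, so the embedding in $L^q(v)$ is compact.

Let $d_0^\pm$ be the Euclidean operators. Then $d^+$ is equivalent to $d_0^+-m\,d_0^-$ for a measurable bundle map $m$ with $\sup|m|<1$. The singular integral $\mathsf S:d_0^+a\mapsto d_0^-a$ is an isometry on $L^2$. The spaces $L^p(v)$ are the $L^p$ spaces of a single metric, so by Riesz–Thorin the norm of $\mathsf S$ tends to 1 as $p\to2$. Hence $1-m\mathsf S$ is invertible for $p$ near 2. Take $R_i=\Delta^{-1}d^*$ and $Q_i=Q_0(1-m\mathsf S)^{-1}$, where $Q_0$ is the co-closed right inverse of $d_0^+$. ∎

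### The linear theory

Choose a smooth function $\chi:N\to[0,1]$ which vanishes near $\operatorname{supp}\theta$ and equals 1 outside a slightly larger set, disjoint from the neck and the ends. For forms with values in the adjoint bundle, define
$$\begin{aligned}
\mathcal E^0&=\{u\in W^{1,q}:\ \chi u\in W^{2,q}\},\\
\mathcal E^1&=\{a\in L^q:\ da\in L^p(\{\chi<1\}),\ \chi a\in W^{1,q}\},\\
\mathcal E^2&=\{b\text{ self-dual}:\ b\in L^p(\{\chi<1\}),\ \chi b\in L^q\}.
\end{aligned}$$
Where $\chi=1$ these are ordinary Sobolev spaces, with $q>4$. Hölder's inequality and $W^{1,q}\subset C^0$ give bounded products
$$\mathcal E^0\times\mathcal E^k\to\mathcal E^k,\qquad W^{1,q}\times\mathcal E^1\to\mathcal E^1,\qquad \mathcal E^1\times L^q\to\mathcal E^2.\tag{3}$$

On $\operatorname{supp}\theta$, functions smooth in either structure belong to $\mathcal E^0$. So we have partitions of unity, and bundles smooth in the two structures can be identified by isomorphisms of class $\mathcal E^0$. Charts meeting $\operatorname{supp}\chi$ are chosen so that $c$ and $\nu$ are smooth in them. Commuting with $\chi$ and using elliptic regularity, we see that $Q_i$ maps $\mathcal E^2$ to $\mathcal E^1$, and that $R_i$ maps $\{a\in L^q:\chi a\in W^{1,q}\}$ to $\mathcal E^0$.

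We use connections modelled on $\mathcal E^1$ and determinant-one gauge transformations modelled on $\mathcal E^0$. The equation is $\mathcal F(A)=0$, where $\mathcal F(A)$ is $F_A^+$ plus the usual holonomy perturbations on the cylinders. These are supported where $\chi=1$. By (3), $\mathcal F$ is a smooth map to $\mathcal E^2$. Let $L_A$ be its derivative. Limits on the ends are irreducible and nondegenerate.

**Lemma 6.** *There is a bounded operator $R:\mathcal E^1\to\mathcal E^0$ with $Rd_A-1$ compact. For every such $R$, the operator $\mathcal D_A=(R,L_A):\mathcal E^1\to\mathcal E^0\oplus\mathcal E^2$ is Fredholm.*

*Proof.* Cover $N$ by finitely many charts and by the ends. On an end, the deformation complex of the constant solution is split exact [3, Ch. 3], which supplies operators as in (2). Take a partition of unity $\rho_i$ and cut-offs $\beta_i$ equal to 1 on $\operatorname{supp}\rho_i$. Put
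$$R=\sum\beta_iR_i\rho_i,\qquad Q=\sum\beta_iQ_i\rho_i.$$
Write $d_A=d+\alpha_i$ locally. On an end, $\alpha_i$ is the decaying difference from the limit. Then (2) gives
$$a=d_ARa+QL_Aa+Ka,\tag{4}$$
where
$$Ka=\sum\beta_iQ_i\big((d\rho_i-\rho_i\alpha_i)\wedge a\big)^+-\sum(d\beta_i+\beta_i\alpha_i)R_i\rho_ia .$$
The derivative of the perturbation is bounded from $L^q$ to $\mathcal E^2$, so it behaves like $\alpha_i\wedge a$ and is omitted from the notation. By (3) and Lemma 5, $K$ is bounded from $L^q$ to $\mathcal E^1$ and compact on $L^q$. Hence $K^2$ is compact on $\mathcal E^1$, and $1-K$ is Fredholm.

The operator $L_AQ-1$ is compact, because it factors through the maps $Q_i$ into $L^q$. So is $L_Ad_A=[\mathcal F(A),\cdot\,]$. Finally,
$$(Rd_A-1)u=\sum\beta_iR_i\big((\rho_i\alpha_i-d\rho_i)u\big).$$
If $u\to0$ weakly in $\mathcal E^0$, then $u\to0$ locally uniformly, and $du\to0$ in $L^q$ on compact subsets of $\{\chi>0\}$. The form $\chi\alpha_i$ is continuous and vanishes where $\chi$ does. So the argument of $R_i$ tends to zero in $L^q$, and its product with $\chi$ tends to zero in $W^{1,q}$. Thus $Rd_A-1$ is compact.

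Put $G=(d_A,Q):\mathcal E^0\oplus\mathcal E^2\to\mathcal E^1$. We have shown that $G\mathcal D_A=1-K$, and that modulo compact operators $\mathcal D_AG$ is triangular with identity diagonal. So $G$ and $\mathcal D_A$ are Fredholm. The second identity persists for any other $R$ as in the statement. ∎

Since $A$ is irreducible, a compact change of $R$ makes it a left inverse of $d_A$, and its kernel is then a slice for the gauge action. The allowed operators $R$ form a convex set, so the determinant line does not depend on the choice. In the smooth case they include $\Delta_A^{-1}d_A^*$, which gives the usual deformation operator.

### Compactness

**Lemma 7.** *Work in a chart disjoint from $\operatorname{supp}\chi$, and let $c_j\to c$ almost everywhere with uniformly bounded distortion. There is an $\epsilon>0$ with the following property. If $A_j$ is $c_j$-anti-self-dual with energy below $\epsilon$, then after gauge transformations a subsequence converges in $\mathcal E^1$ on smaller balls. Moreover, a finite-energy anti-self-dual connection on a punctured ball extends over the puncture in a suitable gauge.*

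*Proof.* Fix $s\in(2,4)$ such that $1-m_j\mathsf S$ is uniformly invertible on the unweighted $L^r$ for $2\le r\le s$. Apply Uhlenbeck's theorem [24] to mollifications of $A_j$ and pass to the limit. This gives a Euclidean Coulomb gauge in which $A_j$ is small in $W^{1,2}$, and so in $L^4$. By Sobolev's inequality, the operator
$$a\mapsto\big(d^*a,\ (da+A_j\wedge a)^{+}\big)$$
is uniformly invertible from forms with gradient in $L^r$ to $L^r$, for $2\le r\le s$. For a cut-off $\beta$, it takes $\beta A_j$ to a form bounded in $L^4$. Hence $\beta A_j$ is bounded in $W^{1,s}$.

Pass to a weak limit $A$. The equation for $\beta(A_j-A)$ has right side tending to zero in $L^r$ for $r<s$, by Rellich's lemma and dominated convergence. So the convergence is strong in $W^{1,r}$. For $p$ close enough to 2, Hölder's inequality gives convergence in $W^{1,p}(v)$, hence in $\mathcal E^1$. The gauge transformations lie in $\mathcal E^0$, since $du=Au-uA'$ when $u$ carries $A$ to $A'$.

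For the last assertion we argue as in [4, §4.4]. The estimates just proved are scale-invariant, so the connection tends to zero, in suitable gauges, on rescaled annuli shrinking to the puncture. Cut it off across these annuli. The resulting connections on a fixed small ball have small energy. Their Coulomb gauges have a weak $W^{1,2}$ limit, which is gauge equivalent to the original connection away from the puncture. The limit is therefore anti-self-dual, and the argument above puts it in $W^{1,s}$. ∎

Since $\mathcal E^0$ is an algebra of continuous functions, local gauges can be patched in the usual way. The Chern–Weil energy formula holds, by mollification in charts. Together with the smooth theory on the rest of $N$, Lemma 7 shows that a sequence of solutions of bounded energy subconverges to a broken solution with finitely many bubbles. Solutions are smooth on $N\setminus Z$ in suitable gauges.

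### Transversality, gluing and orientations

Add a generic holonomy perturbation on a collar in the end $Y'$, as in [11, §3]. For the Sard–Smale argument, consider a functional on $\mathcal E^2$ which annihilates the image of $L_A$ and all these perturbations. On $N\setminus Z$ it solves the adjoint equation. It vanishes on the collar just as in the smooth case, because $A$ is irreducible there. Since $N\setminus Z$ is connected, unique continuation makes it vanish on all of $N\setminus Z$. Forms supported in $N\setminus Z$ are dense in $\mathcal E^2$, so the functional is zero. Thus the moduli spaces, and their one-parameter families, are generically regular.

Gluing takes place on the cylinders, where the spaces are standard. Let $A_T$ be spliced from two regular solutions across a neck of length $T$. By Lemma 6, the deformation complex of each solution has operators satisfying (2), up to a finite-rank projection onto its first cohomology. Patch these operators as in Lemma 6, using cut-offs on the neck with derivatives $O(1/T)$. The error terms now tend to zero in norm. So $\mathcal D_{A_T}$, augmented by the projections, has a uniformly bounded inverse. The second derivative of $\mathcal F$ is uniformly bounded by (3), and the inverse function theorem gives existence and local uniqueness of the glued solution. Compactness and exponential decay on the neck show that every solution near the broken one arises in this way. This is the gluing argument of [3, Ch. 4]. The same patching gives additivity of indices and the gluing isomorphism of determinant lines.

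On $W$, when there is no perturbation in $P$, we may replace $\chi$ by a cut-off $\chi'$ vanishing near all of $P$. Local regularity shows that the solutions are unchanged up to gauge. By (4), if $\mathcal D_Aa$ lies in the smaller spaces then so does $a$. Hence the kernel and cokernel are also unchanged. Using $\chi'$ and the charts of $W$, we can deform $c$ to $[g_W]$ by scaling $m$, which gives a norm-continuous family of Fredholm operators. For a smooth conformal structure, (4) likewise identifies the kernel and cokernel with the usual ones. So the index and determinant line on $W$ are the usual ones.

We orient the determinant lines on $M^*$ by gluing to connections on $P^*$. These orientations are compatible with gluing trajectories, because the orientations on $W$ and $P^*$ are. The same comparison shows that a bubble lowers the index by at least 8. There is therefore no bubbling in any moduli space used below.

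### Proof of Proposition 4

Define $\Theta$ on Floer chains by counting solutions of index zero on $M^*$. The ends of the one-dimensional moduli spaces show that it is a chain map.

*Proof of (a).* Turn on the perturbation along the neck of $W$ and then let $T\to\infty$. The parametrized moduli spaces, with the gluing theorem at $T=\infty$, show that $\Theta\Psi_P$ is represented by the count of index-zero solutions on $(W,c)$ with no perturbation in $P$. It remains to compare this count with a smooth one.

Use the spaces defined by $\chi'$. Mollifying $m$ gives conformal structures $c_j\to c$ almost everywhere. They are smooth on $W$, have uniformly bounded distortion, and agree with $c$ on $\operatorname{supp}\chi'$. Choose the collar perturbation to be generic for $c$ and for all the $c_j$. The count for each $c_j$ represents $\Psi_W$. By Lemma 7 and regularity for $c$, any sequence of index-zero solutions for $c_j$ subconverges to one of the finitely many index-zero solutions $A$ for $c$.

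Let $\mathcal D^j_A$ be the operator at $A$ for any structure on the segment from $c$ to $c_j$. We claim that it is uniformly invertible for large $j$. Its index is zero. So if the claim fails, there are $a_j$ of norm one with $\mathcal D^j_Aa_j\to0$. By (4) and the uniform bounds in Lemma 5, a subsequence converges in $L^q$. Its limit lies in $\ker\mathcal D_A=0$. A second use of (4) gives $a_j\to0$ in $\mathcal E^1$, a contradiction.

The connection $A$ solves the $c_j$-equation up to the error $(m-m_j)F_A^-$, which tends to zero in $\mathcal E^2$. There is thus exactly one $c_j$-solution near $A$, and by the claim it has the same sign. The two counts agree for large $j$.

*Proof of (b).* Let $M_0\subset M^*$ be a large compact piece with smooth boundary, and let $\mathcal B$ be its space of irreducible connections modulo gauge. Slices exist as before, using the Neumann problem in boundary charts. Gauge transformations are continuous, so there is a topological universal $SO(3)$ bundle over $\mathcal B\times M_0$.

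Represent $\sigma$ and $\sigma'$ in slabs of the two cylinders within $M_0$. The slabs give the usual line bundles with Chern classes $-p_1/\sigma$ and $-p_1/\sigma'$. Take generic sections $s$ and $s'$. Counting their zeros on the two-dimensional moduli spaces, with weight $1/4$, defines chain maps $\Theta_\sigma$ and $\Theta_{\sigma'}$. Sliding the slabs down the ends gives, as in the smooth case, chain homotopies from these maps to $\Theta\mu(\sigma)$ and $\mu(\sigma')\Theta$.

Since $\sigma$ and $\sigma'$ are homologous in $M_0$, the two line bundles are topologically isomorphic over $\mathcal B$. Fix an isomorphism. Then $s/s'$ is a continuous, nowhere zero function on the compactified moduli spaces of dimension at most one. Let $H$ have as matrix entries the total change of $\frac1{8\pi}\arg(s/s')$ along the one-dimensional spaces.

Apply the argument principle to each compactified two-dimensional space. The ratio is constant on boundary faces whose component on $M^*$ has index zero. The other faces give
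$$\Theta_\sigma-\Theta_{\sigma'}=\pm\,\partial H\pm H\partial .$$
So the two maps agree on homology. ∎

## 3. An obstruction to lowering the genus

Let $X$ be a closed smooth 4-manifold and $\xi\in H_2(X)$ a class with $\xi\cdot\xi=0$. Let $w$ be a line bundle of degree 1 on $\xi$. For a smooth connected surface $S$ of positive genus representing $\xi$, with tubular neighbourhood $N_S=S\times D^2$, put
$$D_k(S)=\big\langle\Psi_{N_S},\ \mu(S)^k\,\Psi_{X\setminus N_S}\big\rangle,\qquad \gamma(\xi)=\limsup_{k\to\infty}|D_k(S)|^{1/k}.$$
Here $\mu(S)$ is the operator of a lift $S\times\{\mathrm{pt}\}$ of $S$ to $\partial N_S$. Two lifts differ by a *rim class*, meaning a class in the kernel of $H_2(\partial N_S)\to H_2(N_S)$. The operator of a rim class annihilates $\Psi_{N_S}$, so the lift is immaterial. Any lift can be realized by changing the trivialization of $N_S$.

**Lemma 8.** *The number $\gamma(\xi)$ does not depend on $S$.*

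*Proof.* Suppose first that $S$ and $S'$ are disjoint, and let $V=X\setminus(N_S\cup N_{S'})$. The kernel of $H_2(V)\to H_2(X)$ is generated by rim classes. So we can choose lifts of $S$ and $S'$ which are homologous in $V$. The composition and intertwining laws for $\Psi_V$ give $D_k(S)=\pm D_k(S')$.

In general, two homologous connected surfaces become isotopic after adding finitely many tubes to each (Baykur–Sunukjian [1]). The result of adding a thin tube to $S$ is disjoint from a suitable push-off of $S$, so the first case applies at each step. ∎

This argument needs no assumption on $b^+(X)$. We shall use the following form of Muñoz's computation [15], taken from [10, Propositions 7.1 and 7.4].

> Let $S$ have genus $g\ge1$, and let $w$ be pulled back from a bundle of degree 1 on $S$. The eigenvalues of $\mu(S)$ on $I(S\times S^1)$ are $\pm2j$ and $\pm2ij$ for $0\le j\le g-1$. For $g\ge2$, the generalized eigenspace of $2g-2$ is one-dimensional.

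**Proposition 9.** *If $\xi$ is represented by a quasiconformally flat surface $\Sigma$ of genus $g\ge1$, then $\gamma(\xi)\le2g-2$.*

*Proof.* The normal bundle of $\Sigma$ has degree $\xi\cdot\xi=0$. So we have a quasiconformal embedding $\phi$ of an enlargement of $P=\Sigma\times D^2$. By Lemma 3 we may take it to be a diffeomorphism near a point of $\partial P$.

The line bundle dual to $\xi$ is trivial over a compact tube containing $\phi(P)$ in its interior. Choose a generic smooth section with no zeros on that tube, and add handles to its zero set. This gives a smooth connected surface $S$ of positive genus, in the class $\xi$, which misses the tube.

Apply Proposition 4 to $W=X\setminus N_S$. As in Lemma 8, there are lifts $\sigma$ of $\Sigma$ and $\sigma'$ of $S$ which are homologous in $M$. Hence
$$D_k(S)=\pm\big\langle\Psi_{N_S},\ \Theta\,\mu(\sigma)^k\,\Psi_P\big\rangle .$$
The spectral radius of $\mu(\sigma)$ is $2g-2$. ∎

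## 4. The symplectic case

We first show that Proposition 9 is sharp for the fibre of a Lefschetz fibration.

**Proposition 10.** *Let $X\to S^2$ be a relatively minimal Lefschetz fibration with a section, whose fibre $F$ has genus $g\ge2$. Then every quasiconformally flat surface homologous to $F$ has genus at least $g$.*

*Proof.* Let $w$ be dual to the section. We use a theorem of Sivek [20, §8], whose closed version was announced in [10].

> Let $V\to D^2$ be a relatively minimal Lefschetz fibration with closed fibre $F$ of genus $g\ge2$, and let $w$ have odd degree on $F$. Then $\Psi_V$ has non-zero component in the generalized eigenspace of $\mu(F)$ with eigenvalue $2g-2$.

Apply this to $N_F$ and to $X\setminus N_F$. The eigenspaces are one-dimensional and dual to each other, so the two components have non-zero pairing. Therefore $\sum D_k(F)z^k$ has a pole at $z=1/(2g-2)$, and $\gamma([F])\ge2g-2$. Proposition 9 gives the result for competitors of positive genus. A sphere is excluded too, since adding a trivial handle would turn it into a torus. ∎

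*Proof of Theorem 2.* Let $\Sigma=\phi(\Sigma_0)$ be quasiconformally flat and homologous to $C$, where $\phi:U\to X$ is quasiconformal. Write $\xi$ for its class and $K_X$ for the canonical class. For a closed oriented surface $S$ put
$$\delta(S)=2g(S)-2-S\cdot S .$$
The adjunction formula gives $\delta(C)=K_X\cdot\xi$, so we must prove that $\delta(\Sigma)\ge K_X\cdot\xi$.

Perturb and rescale the symplectic form $\omega$ so that it is dual to an integral class $h$, keeping $C$ symplectic. Then $h\cdot h>0$ and $h\cdot\xi>0$. By Lemma 3 we may assume that $\phi$ is a diffeomorphism on a ball $B$ centred on $\Sigma_0$.

*Step 1: an auxiliary surface.* The line bundle dual to $h$ has degree $h\cdot\xi$ on $\Sigma$. It therefore has a section whose restriction to $\Sigma$ vanishes at exactly $h\cdot\xi$ points, all in $\phi(B)$ and all positive and transverse. Make the section smooth and generic on $X$ without creating other zeros on $\Sigma$. Join the components of its zero set by tubes missing $\Sigma$. We obtain a smooth connected surface $H$ in the class $h$ which meets $\Sigma$ only at these points.

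Take thin neighbourhoods $U_1$ of $\Sigma_0$ and $U_2$ of $H$, with $\phi(U_1)\cap U_2\subset\phi(B)$. The smooth structures of $U_1$ and $U_2$ agree on the overlap. They make $U'=\phi(U_1)\cup U_2$ a smooth manifold in which both $\Sigma$ and $H$ are smooth. The inclusion $U'\to X$ is quasiconformal.

*Step 2: multiples.* Let $n$ and $t$ be positive integers. In $U'$ take $n$ push-offs of $H$ and $nt$ push-offs of $\Sigma$. Both normal bundles have non-negative degree, so we can arrange that all intersections are positive transverse double points. Smoothing them gives a connected, quasiconformally flat surface $\Sigma_{n,t}$ in the class $n(h+t\xi)$. Each double point contributes 2 to both $2g-2$ and the self-intersection number. Hence
$$\delta(\Sigma_{n,t})=n\,\delta(H)+nt\,\delta(\Sigma).\tag{5}$$

*Step 3: a pencil.* Since $C\cdot C\ge0$, the Lalonde–McDuff inflation lemma [13] gives a path of symplectic forms $\omega_t$, $t\ge0$, starting at $\omega$ and dual to $h+t\xi$. They all have canonical class $K_X$. Fix an integer $t>0$. For large $n$, Donaldson's theorem [2] gives a Lefschetz pencil with $\omega_t$-symplectic fibres $F$ in the class $n(h+t\xi)$, each with at most one node. We may assume that $n\ge3$ and $g(F)\ge2$.

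Blowing up the $F\cdot F$ base points gives a Lefschetz fibration with a section. To see that it is relatively minimal, suppose that a fibre of the pencil is $F_1\cup F_2$ with $F_1$ a sphere. Then $F_1\cdot F_2=1$ and
$$F_i\cdot F_i=F\cdot F_i-1\ge n-1\ge2 ,$$
so $b^+(X)\ge2$. But a symplectic sphere of positive square forces $X$ to be rational or ruled [12], and then $b^+(X)=1$.

Now blow up $X$ instead at $F\cdot F$ points of $\Sigma_{n,t}$ lying in $U_2$. The proper transform is quasiconformally flat and has the same genus. Under a diffeomorphism between the two blow-ups it represents the fibre class. Proposition 10 gives $g(\Sigma_{n,t})\ge g(F)$. By (5) and the adjunction formula for $F$, this says
$$\delta(H)+t\,\delta(\Sigma)\ \ge\ K_X\cdot h+t\,K_X\cdot\xi .$$
The surface $H$ does not depend on $t$. Dividing by $t$ and letting $t\to\infty$ gives $\delta(\Sigma)\ge K_X\cdot\xi$. ∎
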